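\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\title[The sharp gap for double phase gradient estimates]{Gradient estimates for generalized double phase problems beyond the classical gap bound}
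\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish local Calder\'on-Zygmund estimates for finite energy distributional solutions of equations driven by $a(x)G(|z|)+b(x)H(|z|)$. Here $a$ has small mean oscillation, $b\in C^{0,\beta}$, and $a+b$ is bounded away from zero. The gap between the Young functions $G$ and $H$ may exceed the classical one, and the solution is not assumed to be bounded. For growth exponents $p<q$ we find the exact range: the energy density of the gradient inherits the $L^s$ integrability of that of the datum if and only if
\[
q-p\le\min\Big\{\frac{\beta ps}{n},\ \beta\max\Big\{1,\frac{p-1}{n-1}\Big\},\ \frac{p(p+\beta)}{(n-1-p)_+}\Big\}.
\]
For every $s>1$ and $p\ne n$ this is strictly weaker than $q/p\le1+\beta/n$. The proof rests on a Morrey type estimate for the energy and on a comparison argument that needs no higher integrability.
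\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent The Calder\'on-Zygmund theory of double phase equations has been built around the bound $q/p\le1+\beta/n$, which links the two growth exponents to the H\"older exponent of the modulating coefficient. In this article we show that the theory extends past this bound for all solutions of finite energy. For power growth we determine exactly how far it extends.

Our model, on a bounded open set $\Omega\subset\R^n$ with $n\ge2$, is the scalar equation
\begin{equation}\label{model}
\dv\Big(\big[a(x)G'(|Du|)+b(x)H'(|Du|)\big]\frac{Du}{|Du|}\Big)
=\dv\Big(\big[a(x)G'(|F|)+b(x)H'(|F|)\big]\frac{F}{|F|}\Big).
\end{equation}
The Young functions $G,H$ belong to the class $\N$ of Subsection~\ref{sec:not}, and we fix $p_\pm$ with
\[
1<p_-\le \frac{tG'(t)}{G(t)}\le p_+\qquad\text{for all }t>0 .
\]
For some $\beta\in(0,1]$ and $\mu>0$, the coefficients satisfy
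\begin{equation}\label{coeff}
0\le a\in L^\infty(\Omega),\qquad 0\le b\in C^{0,\beta}(\Omega),\qquad a+b\ge\mu .
\end{equation}
The gap between the phases is measured by a number $m\in(1,n]$. We require
\begin{equation}\label{gap}
G\le\kappa(1+H),\qquad H\le\kappa\big(1+G^{1+\frac\beta m}\big)
\end{equation}
for some $\kappa\ge1$, together with one of the following conditions:
\begin{equation}\label{cases}
\begin{aligned}
&\text{(I)}&& m=n;\\
&\text{(II)}&& p_+\le m<n\quad\text{and}\quad \big(1+\tfrac\beta m\big)(n-1-p_-)\le n-1+\beta;\\
&\text{(III)}&& \tfrac{(n-1)p_-}{p_--1}\le m<n .
\end{aligned}
\end{equation}

\begin{remark}\label{rem:cases}
For $G(t)=t^p$ and $H(t)=t^q$, condition \eqref{gap} reads $1\le q/p\le1+\beta/m$. Thus (I) is the classical range, while (II) and (III) go beyond it. Condition (III) forces $p_->n$. The last inequality of (II) also holds under (I) and (III).
\end{remark}

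Writing $\Psi(x,z):=a(x)G(|z|)+b(x)H(|z|)$, we ask when the implication
\begin{equation}\label{CZ}
\Psi(x,F)\in L^\Theta_{\loc}(\Omega)\ \Longrightarrow\ \Psi(x,Du)\in L^\Theta_{\loc}(\Omega)
\end{equation}
is valid for a given $\Theta\in\N$.

The integrand $|z|^p+b(x)|z|^q$ goes back to Zhikov \cite{Zh}, and it has $(p,q)$-growth in the sense of Marcellini \cite{Ma}. The regularity of its minimizers was established by Baroni, Colombo and Mingione \cite{CM15,CM15b,BCM}. The implication \eqref{CZ} is known in the following settings.
\begin{enumerate}
\item Double phase: Colombo and Mingione \cite{CM16} for $q/p<1+\beta/n$, and De Filippis and Mingione \cite{DM} in the case of equality.
\item Orlicz double phase: Baasandorj, Byun and Oh \cite{BBO}, for $H\lesssim G+G^{1+\beta/n}$.
\item Discontinuous ingredients: H\"ast\"o, Lee and Ok \cite{HLO} for generalized Orlicz growth under mean oscillation conditions, and \cite{BCR,BK} for matrix weights.
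\item Two modulating coefficients: Oh and Pandey \cite{OP}, for $a\in C^{0,\alpha}$ and $H\lesssim G+G^{1+\min\{\alpha,\beta\}/n}$. This is the starting point of the present work.
\end{enumerate}
For general solutions of finite energy, all of these results stay within $q/p\le1+\beta/n$. Larger gaps have been treated when the solution is known beforehand to be bounded, H\"older continuous or more integrable, see \cite{CM15b,CM16,BCM,Ok}. The classical bound is usually called sharp because of the example in \cite{ELM}, but that example needs $p<n<n+\beta<q$. For the density of smooth functions the exact threshold is now known to be $q-p\le\beta\max\{1,\frac{p-1}{n-1}\}$. This follows from the counterexamples of Balci, Diening and Surnachev \cite{BDS} and the positive results of Bul\'i\v cek, Gwiazda and Skrzeczkowski \cite{BGS} and of H\"ast\"o and Ok \cite{HO}. We shall see that gradient estimates meet two further obstructions, and no others.

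The main difficulty is the following. Near $\{b=0\}$, the coefficient $b$ can be frozen on a ball $B_r$ only if $r^m\fint_{B_r}\Psi(x,Du)\,dx$ is small. For $m=n$ this is a consequence of finite energy. For $m<n$ it must be extracted from the equation, at a stage where the usual Sobolev-Poincar\'e and reverse H\"older inequalities are unavailable. In case (II) we trap the solution between two levels, in the spirit of Kilpel\"ainen and Mal\'y \cite{KM}, and bring the levels together by a logarithmic estimate of Moser type \cite{Mo}. In case (III) we use one test function that acts on many scales at once. Radial cut-off functions adapted to the solution, an idea of Bella and Sch\"affner \cite{BS} and Hirsch and Sch\"affner \cite{HS}, let us use Sobolev inequalities in dimension $n-1$. Both coefficients are then frozen simultaneously by Lipschitz truncation, as in the harmonic approximation lemmas of \cite{DSV,BCM}.

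Section~\ref{sec:main} contains the statements and Section~\ref{sec:pre} the standard tools. In Section~\ref{sec:lav} we enlarge the class of test functions and prove a weighted Sobolev-Poincar\'e inequality. Sections~\ref{sec:comp} and~\ref{sec:mor} are devoted to the comparison and Morrey type estimates. The gradient estimate is proved in Section~\ref{sec:proof}, and the counterexamples are given in Section~\ref{sec:sharp}.

\section{Main results}\label{sec:main}
\noindent We consider the equation
\begin{equation}\label{eq}
\dv\A(x,Du)=\dv\B(x,F)\qquad\text{in }\Omega
\end{equation}
under the structure conditions of \cite{OP}. That is, $\A(x,z)=\tilde\A(a(x),b(x),z)$ with $\tilde\A$ of class $C^1$ in $z\ne0$, the field $\B$ is Carath\'eodory, both fields vanish at $z=0$, and
\begin{equation}\label{growth}
\left\{
\begin{aligned}
&|\tilde\A(a,b,z)||z|+|D_z\tilde\A(a,b,z)||z|^2\le L\big(aG(|z|)+bH(|z|)\big),\\
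&\langle D_z\tilde\A(a,b,z)\xi,\xi\rangle|z|^2\ge\nu\big(aG(|z|)+bH(|z|)\big)|\xi|^2,\\
&|\tilde\A(a,b,z)-\tilde\A(a',b',z)||z|\le L\big(|a-a'|G(|z|)+|b-b'|H(|z|)\big),\\
&|\B(x,z)||z|\le L\Psi(x,z)
\end{aligned}\right.
\end{equation}
for all $a,a',b,b'\ge0$, $z\neq0$, $\xi\in\R^n$ and $x\in\Omega$, where $0<\nu\le L$. A \emph{finite energy solution} is a distributional solution $u\in W^{1,1}(\Omega)$ with $\Psi(x,Du),\Psi(x,F)\in L^1(\Omega)$. We abbreviate
\[
\data:=\big(n,m,\kappa,p_-,p_+,s(G),s(H),\nu,L,\beta,\mu,\|a\|_{L^\infty},\|b\|_{L^\infty},[b]_{0,\beta}\big).
\]

\begin{theorem}\label{thm:main}
Assume \eqref{coeff}, \eqref{gap}, \eqref{growth} and one of the conditions in \eqref{cases}, and let $\Theta\in\N$. There are $\delta_0,c>0$, depending only on $\data$ and $s(\Theta)$, with the following property. Suppose that, for some $R_0>0$,
\begin{equation}\label{bmo}
\fint_{B_\rho}|a-(a)_{B_\rho}|\,dx\le\delta_0\qquad\text{whenever }B_\rho\subset\Omega,\ \rho\le R_0 .
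\end{equation}
Let $u$ be a finite energy solution of \eqref{eq}, and suppose that for every open $\Omega_1\Subset\Omega$
\begin{equation}\label{morF}
\omega_F(t):=\sup_{B_\rho\subset\Omega_1,\ \rho\le t}\ \rho^m\fint_{B_\rho}\Psi(x,F)\,dx\longrightarrow0\qquad\text{as }t\to0 .
\end{equation}
Then \eqref{CZ} holds. Moreover, for open sets $\Omega_0\Subset\Omega_1\Subset\Omega$ there is $r_*>0$ such that
\begin{equation}\label{est}
\fint_{B_{R/2}}\Theta(\Psi(x,Du))\,dx\le c\,\Theta\Big(\fint_{B_R}\Psi(x,Du)\,dx\Big)+c\fint_{B_R}\Theta(\Psi(x,F))\,dx+c\,\Theta(1)
\end{equation}
for all $B_R\subset\Omega_0$ with $R\le r_*$. The radius $r_*$ depends only on $\data$, $s(\Theta)$, $R_0$, $\dist(\Omega_0,\partial\Omega_1)$, $\omega_F$, $\|1+\Psi(\cdot,Du)\|_{L^1(\Omega)}$ and, in case \textup{(II)}, on the modulus of absolute continuity of the integral of $\Psi(\cdot,Du)$.
\end{theorem}

\begin{remark}\label{rem:F}
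By H\"older's inequality, \eqref{morF} holds whenever $\Psi(x,F)\in L^{n/m}_{\loc}(\Omega)$. It is therefore no restriction in \eqref{CZ} if $\Theta(t)\gtrsim t^{n/m}$ for large $t$, and in particular if $m=n$.
\end{remark}

Case (I) alone contains the main theorem of \cite{OP}. Indeed, the hypotheses there imply \eqref{gap} with $m=n$, as well as \eqref{bmo}, and Jensen's inequality bounds $\omega_F$ in terms of $\Theta$ and $\|\Theta(\Psi(\cdot,F))\|_{L^1(\Omega_1)}$. In this case we replace $\min\{\alpha,\beta\}$ by $\beta$, allow $a$ to be discontinuous, and obtain a constant $c$ that is independent of $u$ and $F$. The main novelty lies in cases (II) and (III). For power growth they give a complete answer, endpoints included.

\begin{theorem}\label{thm:sharp}
Let $n\ge2$, $1<p<q$, $\beta\in(0,1]$, $s>1$, and $G(t)=t^p/p$, $H(t)=t^q/q$. Consider the condition
\begin{equation}\label{sharp}
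q-p\le\min\Big\{\frac{\beta ps}{n},\ \ \beta\max\Big\{1,\frac{p-1}{n-1}\Big\},\ \ \frac{p(p+\beta)}{(n-1-p)_+}\Big\},
\end{equation}
where the last entry is $+\infty$ if $p\ge n-1$.
\begin{enumerate}
\item Assume \eqref{sharp}, \eqref{coeff}, \eqref{growth}, and \eqref{bmo} with $\delta_0=\delta_0(\data,s)$. Then every finite energy solution of \eqref{eq} satisfies
\[
\Psi(x,F)\in L^s_{\loc}(\Omega)\ \Longrightarrow\ \Psi(x,Du)\in L^s_{\loc}(\Omega),
\]
and for such $F$ the estimate \eqref{est} holds with $\Theta(t)=t^s$.
\item If \eqref{sharp} fails, then on $\Omega=(-1,1)^n$ there are $0\le b\in C^{0,\beta}(\Omega)$, a field $F$ and a finite energy solution of \eqref{model} with $a\equiv1$ such that $\Psi(x,F)\in L^s(\Omega)$ and $\Psi(x,Du)\notin L^s_{\loc}(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $p\ne n$, each entry in \eqref{sharp} is larger than the classical value $\beta p/n$. So Theorem~\ref{thm:sharp} enlarges the range of \cite{CM16,DM} for every $s>1$, already when $a\equiv1$. For example, let $\beta=1$. For $(n,p)=(3,2)$ the bound $q-p\le\frac23$ becomes $q-p\le\min\{\frac{2s}3,1\}$. For $(n,p)=(15,2)$ the bound $\frac2{15}$ becomes $\min\{\frac{2s}{15},\frac12\}$, and for $(n,p)=(2,4)$ the bound $2$ becomes $\min\{2s,3\}$. Letting $s\downarrow1$ shows, for every $p$, that $q/p\le1+\beta/n$ is exactly the condition for the implication to hold for all $s>1$ at once.
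\end{remark}

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}\label{sec:not}
We write $(w)_U=\fint_Uw\,dx$ for averages and $A_r:=B_r\setminus\overline{B_{r/2}}$. Unless stated otherwise, $c\ge1$ depends only on $\data$, and $c_\tau$ depends in addition on $\tau$. A \emph{standard cut-off for $B_r$} is a Lipschitz function $\eta$ with $\chi_{B_{r/2}}\le\eta\le\chi_{B_{3r/4}}$ and $|D\eta|\le8/r$. A Young function evaluated at a vector is understood to be evaluated at its length.

The class $\N$ consists of the Young functions $\Upsilon\in C^1([0,\infty))\cap C^2((0,\infty))$ with $\Upsilon(0)=\Upsilon'(0)=0$ and $1/s(\Upsilon)\le t\Upsilon''(t)/\Upsilon'(t)\le s(\Upsilon)$ for all $t>0$ and some $s(\Upsilon)\ge1$.

\subsection{Orlicz-Sobolev spaces}
Put $Q:=1+\max\{s(G),s(H)\}$. In this subsection $\Upsilon$ is any nonzero combination of $G$ and $H$ with nonnegative constant coefficients. Then $\Upsilon\in\N$ with $s(\Upsilon)\le Q-1$, so that $\Lambda^{Q/(Q-1)}\Upsilon(t)\le\Upsilon(\Lambda t)\le\Lambda^Q\Upsilon(t)$ for $\Lambda\ge1$. This gives the Young inequalities
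\begin{equation}\label{young}
\frac{\Upsilon(t_1)}{t_1}\,t_2\le\min\big\{\tau\Upsilon(t_1)+\tau^{1-Q}\Upsilon(t_2),\ \tau\Upsilon(t_2)+\tau^{1-Q}\Upsilon(t_1)\big\},\qquad 0<\tau\le1 .
\end{equation}
We also have $\Lambda^{p_-}G(t)\le G(\Lambda t)\le\Lambda^{p_+}G(t)$ for $\Lambda\ge1$, and hence
\begin{equation}\label{ratio}
(t_2/t_1)^{p_-}\le1+G(t_2)/G(t_1).
\end{equation}

We freely use the maximal inequality $\int\Upsilon(Mg)\,dx\le c\int\Upsilon(g)\,dx$ and the Poincar\'e inequality $\int_U\Upsilon(|w-(w)_U|/r)\le c\int_U\Upsilon(Dw)$. Here $U$ is $B_r$, $A_r$, or a spherical cap of radius $r$ smaller than a hemisphere. For $w\in W^{1,1}_0(B_r)$ the mean value can be omitted. In addition, for every measurable $S\subset B_r$,
\begin{equation}\label{sob}
\int_S\Upsilon\Big(\frac{|w|}r\Big)dx\le c\Big(\frac{|S|}{|B_r|}\Big)^{1/n}\int_{B_r}\Big[\Upsilon\Big(\frac{|w|}r\Big)+\Upsilon(Dw)\Big]dx .
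\end{equation}
To see this, apply H\"older's inequality and the embedding $W^{1,1}\subset L^{n/(n-1)}$ to $\Upsilon(|w|/r)$, and estimate its gradient by \eqref{young}.

The next three lemmas are known.

\begin{lemma}[Lipschitz truncation \cite{AF,DSV}]\label{lem:lip}
Let $B$ be a ball, $w\in W^{1,1}_0(B)$ and $t>0$. There is $\bar w\in W^{1,\infty}_0(B)$ with $|D\bar w|\le c(n)t$ and $D\bar w=Dw$ a.e.\ in $B\cap\{M(|Dw|\chi_B)\le t\}$.
\end{lemma}

\begin{lemma}[Lieberman \cite{Li}]\label{lem:lieb}
Let $a_0,b_0\ge0$ be constants, not both zero, and let $\Psi_0=a_0G+b_0H$. If $v\in W^{1,\Psi_0}(B_r)$ is a weak solution of $\dv\tilde\A(a_0,b_0,Dv)=0$, then
\[
\sup_{B_{r/2}}\Psi_0(Dv)\le c(n,Q,\nu,L)\fint_{B_r}\Psi_0(Dv)\,dx .
\]
\end{lemma}

\begin{lemma}[{\cite[Lemma 6.1]{Gi}}]\label{lem:iter}
Let $X\ge0$ be bounded on $[R/2,R]$, and let $C_1,C_2,k\ge0$. If $X(r_1)\le\frac12X(r_2)+C_1(r_2-r_1)^{-k}+C_2$ whenever $R/2\le r_1<r_2\le R$, then $X(R/2)\le c(k)(C_1R^{-k}+C_2)$.
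\end{lemma}

\subsection{Energy density and flux}
From here to the end of Section~\ref{sec:proof}, we assume \eqref{coeff}, \eqref{gap}, \eqref{growth} and one of the conditions in \eqref{cases}, and $u$ is a finite energy solution. Set $\Phi(x,t):=G(t)+b(x)H(t)$. Since $\mu G\le aG+\kappa b(1+H)$, we have
\begin{equation}\label{equiv}
\Psi\le c\,\Phi,\qquad \Phi\le c\,(\Psi+1).
\end{equation}
As usual (see \cite{DE}), the ellipticity in \eqref{growth} implies
\begin{equation}\label{mono}
\langle\tilde\A(a,b,z_1)-\tilde\A(a,b,z_2),z_1-z_2\rangle\ge\frac1c\,\frac{(aG+bH)(|z_1|+|z_2|)}{(|z_1|+|z_2|)^2}\,|z_1-z_2|^2 .
\end{equation}
We shall work with
\[
e:=\Phi(x,Du),\qquad f:=\Psi(x,F)+1,\qquad \sigma:=\A(x,Du)-\B(x,F),\qquad E:=\int_\Omega e\,dx .
\]
The equation says that $\dv\sigma=0$. By \eqref{young}, \eqref{equiv} and \eqref{mono},
\begin{equation}\label{flux}
\langle\sigma,Du\rangle\ge\frac ec-cf,\qquad
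\eta^{Q-1}|\sigma|\,t\le\tau\eta^Q(e+f)+c\,\tau^{1-Q}\Phi(x,t)
\end{equation}
for $t\ge0$, $\tau\in(0,1]$ and $\eta\in[0,1]$. For the second inequality, use \eqref{young} with $\tau\eta/c$ in place of $\tau$.

\section{Lavrentiev phenomenon and a Sobolev-Poincar\'e inequality on spheres}\label{sec:lav}
\noindent We first show that all functions of finite energy are admissible test functions. For power growth, the underlying density results are those of \cite{ELM}, \cite{BGS} and \cite{HO} in cases (I), (II) and (III), respectively. We include a short proof of the form that we need.

\begin{lemma}\label{lem:test}
If $\varphi\in W^{1,1}(\Omega)$ has compact support and $\Phi(x,D\varphi)\in L^1(\Omega)$, then $\int_\Omega\langle\sigma,D\varphi\rangle\,dx=0$.
\end{lemma}

\begin{proof}
By \eqref{flux} we have $|\sigma||D\varphi|\in L^1$, so after truncation we may assume that $\varphi$ is bounded. Let $k_\ve$ be a standard mollifier supported in $B_\ve$, and let $C$ denote constants independent of $\ve$. We shall find functions $\varphi_\ve$, supported in $\supp\varphi$, such that $|D\varphi_\ve|\le|D\varphi|$, $D\varphi_\ve\to D\varphi$ in $L^1$, and $\psi_\ve:=\varphi_\ve*k_\ve$ satisfies
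\begin{equation}\label{moll}
G(D\psi_\ve)\le C\ve^{-m}.
\end{equation}

This suffices. Indeed, \eqref{gap} and \eqref{moll} give $\ve^\beta H(D\psi_\ve)\le C(1+G(D\psi_\ve))$. Since $b(x)\le\inf_{B_\ve(x)}b+C\ve^\beta$, Jensen's inequality yields
\[
\Phi(x,D\psi_\ve)\le C\big(1+\Phi(\cdot,D\varphi)*k_\ve\big).
\]
The right-hand side is equi-integrable and $D\psi_\ve\to D\varphi$ in $L^1$. By Vitali's theorem,
\begin{equation}\label{modconv}
\int_\Omega\Phi(x,D\psi_\ve-D\varphi)\,dx\to0 .
\end{equation}
Using \eqref{flux}, we can now pass to the limit in $\int\langle\sigma,D\psi_\ve\rangle\,dx=0$.

In cases (I) and (II) take $\varphi_\ve=\varphi$. In case (I), \eqref{moll} is Jensen's inequality. In case (II), it follows from $|D\psi_\ve|\le C/\ve$ and $p_+\le m$.

In case (III), $\varphi$ is continuous. Divide $\R^n$ into closed cubes $P$ of side $\ve$, and call $P$ bad if $\lambda_P:=\fint_{3P}G(D\varphi)\,dx>\ve^{-m}$. The union $U_\ve$ of the triples of the bad cubes has measure at most $C\ve^m$. For a bad cube, Morrey's inequality, \eqref{ratio} and (III) give
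\[
\operatorname*{osc}_{3P}\varphi\le C\ve\lambda_P^{1/p_-}\le C\ve^{1+m(1-1/p_-)}\lambda_P\le C\int_{3P}G(D\varphi)\,dx .
\]
Thus $Z_\ve:=\varphi(U_\ve)$ is a finite union of intervals, and $|Z_\ve|\le C\int_{U_\ve}G(D\varphi)\,dx\to0$. Put $\varphi_\ve:=\int_0^{\varphi}\chi_{\R\setminus Z_\ve}(t)\,dt$. Then $D\varphi_\ve=\chi_{\{\varphi\notin Z_\ve\}}D\varphi$, which tends to $D\varphi$ in $L^1$ by the coarea formula. On bad cubes $D\psi_\ve=0$, and on the other cubes \eqref{moll} follows from Jensen's inequality.
\end{proof}

Let $w=u-k$ or $w=(u-k)_+$ with $k\in\R$, and let $\eta$ be a standard cut-off for $B_r\Subset\Omega$. Testing with $\eta^Qw$ and using \eqref{flux}, we obtain the Caccioppoli inequality
\begin{equation}\label{cacc}
\int_{B_{r/2}}\Phi(x,Dw)\,dx\le c\int_{A_r}\Phi(x,|w||D\eta|)\,dx+c\int_{B_r}f\,dx .
\end{equation}
The test function is admissible whenever the right-hand side is finite. The next lemma selects $\eta$ so that this side is under control.

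\begin{lemma}\label{lem:cut}
Let $r\le1\le K$, and let $\hat b\ge0$ satisfy $[\hat b]_{0,\beta}\le K$ and $\hat b\le Kr^\beta$ on $B_r$. Let $1\le\lambda\le r^{-m}$, and let $w\in W^{1,1}(A_r)$ satisfy
\[
\fint_{A_r}\big[G(|w|/r)+G(Dw)+\hat bH(Dw)\big]dx\le\lambda .
\]
Then there is a standard cut-off $\eta$ for $B_r$ such that
\[
\fint_{A_r}\hat b\,H(|w||D\eta|)\,dx\le cK(r^m\lambda)^{\frac\beta{2m}}\lambda .
\]
\end{lemma}

\begin{proof}
Let the ball be centered at $0$, and put $d:=n-1$ and $\gamma:=1+\beta/m$.

\step{Step 1: Choice of spheres.} Let $U$ be the set of $\rho\in(r/2,3r/4)$ such that $w\in W^{1,1}(\partial B_\rho)$ and the integrand in the hypothesis has mean at most $c(n)\lambda$ on $\partial B_\rho$. If $c(n)$ is large, then $|U|\ge r/8$. The function $\eta(x):=|U\cap(|x|,r)|/|U|$ is a standard cut-off, and $D\eta(x)=0$ for a.e.\ $x$ with $|x|\notin U$. It is therefore enough to estimate $\fint_S\hat bH(|w|/r)$ for $S=\partial B_\rho$ with $\rho\in U$.

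\step{Step 2: An unweighted inequality.} Let $\ell:=\max\{1,\gamma d/(d+\beta)\}$. By Remark~\ref{rem:cases},
\begin{equation}\label{ell}
1\le\ell\le\gamma,\qquad d+\beta-d\gamma/\ell\ge0,\qquad \ell(d-p_-)\le d .
\end{equation}
By \eqref{ratio}, the function $g:=G(|w|/r)^{1/p_-}$ satisfies $(r|Dg|)^{p_-}\le c\,[G(|w|/r)+G(Dw)]$. The last inequality in \eqref{ell} gives $W^{1,p_-}(S)\subset L^{\ell p_-}(S)$. Hence
\begin{equation}\label{sph}
\Big(\fint_SG(|w|/r)^\ell\Big)^{1/\ell}\le c\lambda .
\end{equation}

\step{Step 3: A covering adapted to $\hat b$.} Fix $\tau\in(0,1]$. To each $x\in S$ with $\hat b(x)>0$ attach the radius $\varrho(x):=\frac\tau4(\hat b(x)/2K)^{1/\beta}\le\tau r/4$. On the cap $S\cap B_{\varrho(x)}(x)$ we have
\[
\tfrac12\hat b(x)\le\hat b\le2\hat b(x)\le cK\tau^{-1}\varrho(x)^\beta .
\]
By the Besicovitch theorem, countably many such caps $D_i$, with radii $\varrho_i$ and bounded overlap, cover $S\cap\{\hat b>0\}$. Let $w_i:=(w)_{D_i}$. The Poincar\'e inequality and the convexity of $H$ give
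\[
\int_{D_i}\hat bH(|w-w_i|/r)\le c\tau\int_{D_i}\hat bH(Dw).
\]
By \eqref{gap}, Jensen's inequality and the second inequality in \eqref{ell},
\begin{align*}
\int_{D_i}\hat bH(|w_i|/r)&\le cKr^\beta|D_i|+\frac{cK}\tau\varrho_i^{d+\beta}\Big(\varrho_i^{-d}\int_{D_i}G(|w|/r)^\ell\Big)^{\gamma/\ell}\\
&\le cKr^\beta|D_i|+\frac{cK}\tau r^{d+\beta}\Big(r^{-d}\int_{D_i}G(|w|/r)^\ell\Big)^{\gamma/\ell}.
\end{align*}
We sum over $i$. Since $\gamma/\ell\ge1$ and $\lambda\ge1$, \eqref{sph} yields
\[
\fint_S\hat bH(|w|/r)\le c\tau\lambda+cK\tau^{-1}r^\beta\lambda^\gamma=c\big(\tau+K\tau^{-1}(r^m\lambda)^{\beta/m}\big)\lambda .
\]
The choice $\tau=(r^m\lambda)^{\beta/(2m)}$ finishes the proof.
\end{proof}

\section{Comparison estimate}\label{sec:comp}
\noindent In this section we freeze both coefficients. The two alternatives in \eqref{phase} correspond to the $G$-phase and the $(G,H)$-phase.

\begin{theorem}\label{thm:comp}
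There is $N=N(\data)\ge1$ such that for every $\ve\in(0,1)$ there is $\delta=\delta(\data,\ve)\in(0,1)$ with the following property. Let $B=B_r(x_0)\Subset\Omega$ with $r\le\delta$, and let $\lambda>0$ satisfy
\[
\fint_Be\,dx\le\lambda,\qquad\fint_Bf\,dx\le\delta\lambda,\qquad\fint_B|a-(a)_B|\,dx\le\delta .
\]
If
\begin{equation}\label{phase}
r^m\lambda\le\delta\qquad\text{or}\qquad r^\beta\le\delta\,b(x_0),
\end{equation}
then
\[
\int_{B_{r/4}\cap\{e>N\lambda\}}e\,dx\le\ve\lambda|B| .
\]
\end{theorem}

\begin{proof}
Note that $\lambda\ge1$, because $f\ge1$. We write $o(1)$ for any quantity bounded by a function of $\delta$ and $\data$ that tends to zero with $\delta$. The parameter $\tau\in(0,1)$ is arbitrary.

\step{Step 1: The frozen problem.} Put
\[
a_0:=(a)_B,\quad b_0:=\inf_Bb,\quad\hat b:=b-b_0,\quad\Psi_0:=a_0G+b_0H,\quad\Phi_0:=G+b_0H,
\]
and let $\A_0:=\tilde\A(a_0,b_0,\cdot)$ and $t_0:=\Psi_0^{-1}(\lambda)$. We have $\hat b\le cr^\beta$ on $B$, so $a_0+b_0\ge\mu/2$ for small $\delta$. As in \eqref{equiv}, it follows that $\Psi_0\le c\Phi_0\le c(\Psi_0+1)$. In particular $\Phi_0(t_0)\le c\lambda$.

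In the first alternative of \eqref{phase}, \eqref{gap} gives $r^\beta H(t_0)\le c\delta^{\beta/m}\lambda$. In the second, $\hat b\le c\delta b(x_0)$ on $B$, and hence $\hat b\le c\delta b_0$ for small $\delta$. In both cases
\begin{equation}\label{t0}
\hat bH(t_0)\le o(1)\lambda,\qquad\Phi(x,t_0)\le c\lambda\qquad\text{on }B .
\end{equation}
By \eqref{growth} and \eqref{young},
\[
t_0|\sigma-\A_0(Du)|\le c\tau(e+\lambda)+c_\tau\big[|a-a_0|G(t_0)+\hat bH(t_0)+f\big].
\]
Consequently
\begin{equation}\label{almost}
t_0\fint_B|\sigma-\A_0(Du)|\,dx\le o(1)\lambda .
\end{equation}

Since $\Psi_0(Du)\le ce$, the theory of monotone operators provides $v\in u+W^{1,\Psi_0}_0(B)$ with $\dv\A_0(Dv)=0$. Let $w:=u-v$. Testing the equation for $v$ with $w$ and applying Lemma~\ref{lem:lieb}, we get
\begin{equation}\label{v}
\fint_B\big[\Phi_0(Dv)+\Phi_0(Dw)\big]dx\le c\lambda,\qquad\sup_{B_{r/2}}|Dv|\le ct_0 .
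\end{equation}

\step{Step 2: Smallness of $Dw$ in $L^1$.} Let $O_j:=B\cap\{M(|Dw|\chi_B)>2^jt_0\}$. The maximal inequality gives $\sum_{j\ge1}\Psi_0(2^jt_0)|O_j|\le c\lambda|B|$. Given $J\in\mathbb N$, we can thus choose $j\in\{1,\dots,J\}$ with
\[
\Psi_0(2^jt_0)|O_j|\le c\lambda|B|/J,\qquad\text{and hence}\qquad|O_j|\le c|B|/J .
\]
Let $\bar w$ be given by Lemma~\ref{lem:lip} at the level $2^jt_0$. Testing both equations with $\bar w$ and using \eqref{almost}, we find
\[
\int_B\langle\A_0(Du)-\A_0(Dv),D\bar w\rangle\,dx=\int_B\langle\A_0(Du)-\sigma,D\bar w\rangle\,dx\le2^Jo(1)\lambda|B| .
\]
Estimating the integral over $O_j$ by \eqref{young}, we obtain
\[
\int_{B\setminus O_j}\langle\A_0(Du)-\A_0(Dv),Dw\rangle\,dx\le\big(2^Jo(1)+c\tau+c_\tau/J\big)\lambda|B| .
\]
We let $J=J(\delta)$ tend to infinity so slowly that $2^Jo(1)$ still tends to zero. Then the last integral is at most $o(1)\lambda|B|$, and $|O_j|\le o(1)|B|$. Distinguishing whether or not $|Dw|\le\tau(|Du|+|Dv|)$, we see from \eqref{mono} that
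\[
\Psi_0(Dw)\le\tau\Psi_0(|Du|+|Dv|)+c\tau^{-2}\langle\A_0(Du)-\A_0(Dv),Dw\rangle .
\]
So $\int_{B\setminus O_j}\Psi_0(Dw)\,dx\le o(1)\lambda|B|$. By \eqref{young}, $|Dw|/t_0$ is bounded both by $\tau+c_\tau\Psi_0(Dw)/\lambda$ and by $c_\tau+\tau\Psi_0(Dw)/\lambda$. Using the first bound outside $O_j$ and the second in $O_j$, we conclude that
\begin{equation}\label{L1}
\fint_B\frac{|w|}r\,dx\le c\fint_B|Dw|\,dx\le o(1)t_0 .
\end{equation}

\step{Step 3: Smallness in energy.} By \eqref{L1}, the set $S=\{|w|>\tau rt_0\}$ has measure at most $o(1)|B|/\tau$. Hence \eqref{sob}, \eqref{v} and the Poincar\'e inequality give $\fint_B\Phi_0(|w|/r)\,dx\le o(1)\lambda$. By \eqref{t0} and \eqref{v},
\[
\Phi(x,Dw)\le c(e+\lambda),\qquad|\A(x,Dv)|\le c\lambda/t_0\qquad\text{on }B_{r/2}.
\]
There is a standard cut-off $\eta$ for $B_{r/2}$ with
\begin{equation}\label{low}
\int_B\Phi(x,|w||D\eta|)\,dx\le o(1)\lambda|B| .
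\end{equation}
Indeed, $\Phi=\Phi_0+\hat bH$. In the first alternative of \eqref{phase} we apply Lemma~\ref{lem:cut} on $B_{r/2}$ at the level $c\lambda$. In the second we have $\hat b\le b_0$, and any standard cut-off works.

Lemma~\ref{lem:test} with $\varphi=\eta w$ gives
\[
\int_B\eta\langle\A(x,Du)-\A(x,Dv),Dw\rangle\,dx
=\int_B\eta\langle\B(x,F)-\A(x,Dv),Dw\rangle\,dx-\int_Bw\langle\sigma,D\eta\rangle\,dx .
\]
The right-hand side is at most $o(1)\lambda|B|$. This follows from \eqref{young} for the term with $F$, from \eqref{L1} for the term with $Dv$, and from \eqref{flux} and \eqref{low} for the last term. The integrand on the left is nonnegative. If $N=N(\data)$ is large, then $|Du|\ge2|Dv|$ on $B_{r/4}\cap\{e>N\lambda\}$, and there the integrand is at least $e/c$ by \eqref{mono} and \eqref{equiv}. The theorem follows.
\end{proof}

\section{Morrey type estimates}\label{sec:mor}
\noindent We now show that \eqref{phase} can be verified on all small balls. The essential point is to find one scale at which the energy is small.

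\begin{lemma}\label{lem:start}
Let $K\ge1$, $\delta_1\in(0,1)$ and $R\in(0,1]$. There are $\omega=\omega(\data,K,\delta_1)>0$ and $r_*\in(0,R)$ with the following property. If $B_R(x_0)\Subset\Omega$ and
\[
b(x_0)\le Kr_*^\beta,\qquad\sup_{\rho\le R}\rho^m\fint_{B_\rho(x_0)}f\,dx\le\omega ,
\]
then $\rho^m\fint_{B_\rho(x_0)}e\,dx\le\delta_1$ for some $\rho\in[r_*,R]$. The radius $r_*$ depends only on $\data$, $K$, $\delta_1$, $R$, $E$ and, in case \textup{(II)}, on the modulus of absolute continuity of the integral of $e$.
\end{lemma}

\begin{proof}
Let $x_0=0$. In this proof $c$ may depend on $K$. We use three parameters, on which $c$ does not depend. They are fixed in the following order: first $T=T(\data,K)\ge1$ is large, then $\delta\le(T+1)^{-Q}$ is small, and finally $\omega\le\delta$ is small. Put
\[
\lambda_\rho:=\delta\rho^{-m},\qquad t_\rho:=G^{-1}(\lambda_\rho),\qquad h_\rho:=\rho t_\rho .
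\]
Then, for $\rho\le R$,
\begin{equation}\label{scales}
1\le\fint_{B_\rho}f\,dx\le\frac\omega\delta\lambda_\rho\le\lambda_\rho,\qquad2^{m/p_+}t_\rho\le t_{\rho/2}\le2^{m/p_-}t_\rho .
\end{equation}
For $\rho\in[r_*,R]$ we have $b\le c\rho^\beta$ on $B_\rho$. Also $1\le G(zt_\rho)\le\rho^{-m}$ for $1\le z\le T+1$. Hence \eqref{gap} gives
\begin{equation}\label{Gphase}
\Phi(x,zt_\rho)\le c\,G(zt_\rho)\le cz^Q\lambda_\rho\qquad\text{for }x\in B_\rho,\quad1\le z\le T+1 .
\end{equation}
It suffices to find $\rho\in[2r_*,R]$ with
\begin{equation}\label{goal}
\fint_{B_{\rho/2}}e\,dx\le cT^Q\lambda_\rho ,
\end{equation}
since we may then require $cT^Q\delta\le\delta_1$.

\step{Case (I).} Take an integer $J\ge1+c(n)E/\delta$ and let $r_*:=2^{-J}R$. One of the $J$ disjoint annuli $A_\rho$, $\rho=R,R/2,\dots,2r_*$, carries energy at most $E/J$. For this annulus $\fint_{A_\rho}e\,dx\le\lambda_\rho$. By the Poincar\'e inequality, Lemma~\ref{lem:cut} applies to $w=u-(u)_{A_\rho}$ and $\hat b=b$ at the level $c\lambda_\rho$, provided $c\delta\le1$. Then \eqref{cacc} gives \eqref{goal}.

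\step{Case (II).} Here $m\ge p_+$, so $h_{\rho/2}\ge h_\rho$ by \eqref{scales}. Define
\[
Y(k,\rho):=\frac1{|B_\rho|}\int_{B_\rho\cap\{u>k\}}\Big[e+G\Big(\frac{u-k}\rho\Big)\Big]dx .
\]
We call $k$ an \emph{upper level at scale $\rho$} if $Y(k,\rho)\le\lambda_\rho$. We call $l$ a \emph{lower level} if $-l$ is an upper level for $-u$. The arguments below are invariant under $(u,\sigma)\mapsto(-u,-\sigma)$, so they apply to lower levels as well. All radii that occur lie in $[r_*,R]$.

\smallskip\noindent\emph{Step 1: A decay inequality.} Let $\Lambda\ge1$ with $c\Lambda\delta\le1$. Suppose that $Y(k,\rho)\le\Lambda\lambda_\rho$ and $|B_\rho\cap\{u>k\}|\le\vartheta|B_\rho|$. We apply \eqref{sob}, Lemma~\ref{lem:cut} with $\hat b=b$, and \eqref{cacc} to $w=(u-k)_+$. This gives
\begin{equation}\label{decay}
Y(k,\rho/2)\le c\Big[\Lambda\vartheta^{1/n}+\Lambda(\Lambda\delta)^{\frac\beta{2m}}+\frac\omega\delta\Big]\lambda_\rho .
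\end{equation}

\smallskip\noindent\emph{Step 2: There is $C_0=C_0(\data,K)\ge1$ such that, if $k$ is an upper level at scale $\rho$, then $k+C_0h_\rho$ is an upper level at scale $\rho/4$.}

By Chebyshev's inequality, Step 1 applies to $k+C_0h_\rho$ with $\Lambda=1$ and $\vartheta=1/C_0$. Since $Y(\cdot,\rho/4)\le cY(\cdot,\rho/2)$, it remains to take $C_0$ large and $\delta$, $\omega/\delta$ small.

\smallskip\noindent\emph{Step 3: Let $C_1:=C_0+1$. If $k$ is an upper level at scale $\rho$ and $u\le k-Th_\rho$ on at least half of $B_{\rho/2}$, then $k-C_1h_\rho$ is an upper level at scale $\rho/4$.}

We drop the index $\rho$ from $\lambda,t,h$ and take $T>C_1$. Put $S:=B_\rho\cap\{k-Th<u<k\}$ and
\[
z:=1+\min\Big\{T,\frac{(k-u)_+}h\Big\},\qquad\varphi:=h\int_z^{T+1}\frac{dy}{G(yt)} .
\]
Then $D\varphi=\chi_SDu/G(zt)$ in $B_\rho$, and $\varphi=0$ where $u\le k-Th$. Since $p_->1$, we also have $0\le\varphi\le chz/G(zt)$. We test with $\eta^Q\varphi$, where $\eta$ is a standard cut-off for $B_\rho$. By \eqref{flux}, \eqref{scales} and \eqref{Gphase},
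\begin{align*}
\int_S\frac{\eta^Qe}{G(zt)}\,dx&\le c\int_{B_\rho}\frac f\lambda\,dx+c\int_{B_\rho\cap\{u>k-Th\}}\frac{\eta^{Q-1}|\sigma|zt}{G(zt)}\,dx\\
&\le\frac12\int_S\frac{\eta^Qe}{G(zt)}\,dx+\int_{B_\rho\cap\{u\ge k\}}\frac e\lambda\,dx+c|B_\rho| .
\end{align*}
Since $k$ is an upper level and $e=0$ a.e.\ on $\{u=k\}$, we obtain
\begin{equation}\label{log}
\int_{S\cap B_{\rho/2}}\frac e{G(zt)}\,dx\le c|B_\rho| .
\end{equation}
On $S$ we have $\rho|D\log z|=|Du|/(zt)\le1+e/G(zt)$. The function $\log((T+1)/z)$ vanishes on half of $B_{\rho/2}$. So \eqref{log} and the Poincar\'e inequality give $\fint_{B_{\rho/2}}\log((T+1)/z)\,dx\le c$. Therefore
\[
\frac{|B_{\rho/2}\cap\{u>k-C_1h\}|}{|B_{\rho/2}|}\le\vartheta:=\frac c{\log\big((T+1)/(C_1+1)\big)} .
\]
On $\{u>k-C_1h\}$ we have $G(zt)\le(C_1+1)^Q\lambda$. Hence \eqref{log} and $Y(k,\rho)\le\lambda$ imply $Y(k-C_1h,\rho/2)\le\Lambda\lambda_{\rho/2}$, where $\Lambda=\Lambda(\data,K)$ does not depend on $T$. The claim follows from \eqref{decay} at the scale $\rho/2$, on choosing $T$ large and then $\delta$ and $\omega/\delta$ small.

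\smallskip\noindent\emph{Step 4: Iteration.} The set $B_R\cap\{|u-(u)_{B_R}|>Jh_R\}$ has measure at most $cE/J$, by the Poincar\'e inequality. By \eqref{sob} and the absolute continuity of the integral of $e$, there is an integer $J$, with the dependence stated for $r_*$, such that
\[
k_0:=(u)_{B_R}+Jh_R\qquad\text{and}\qquad l_0:=(u)_{B_R}-Jh_R
\]
are an upper and a lower level at scale $R$. Put $\rho_j:=4^{-j}R$ and $r_*:=\rho_{2J+1}$.

Suppose that $k_j$ and $l_j$ are an upper and a lower level at scale $\rho_j$, and that $k_j-l_j>2Th_{\rho_j}$. Then one of the sets $\{u\le k_j-Th_{\rho_j}\}$ and $\{u\ge l_j+Th_{\rho_j}\}$ fills at least half of $B_{\rho_j/2}$. We apply Step 3 to the corresponding level and Step 2 to the other one. This yields levels at scale $\rho_{j+1}$ with
\[
0<k_{j+1}-l_{j+1}=k_j-l_j-h_{\rho_j}\le k_j-l_j-h_R .
\]
So the process stops at some $j\le2J$. At $\rho=\rho_j$ we then have levels $k,l$ with $0<k-l\le2Th_\rho$. Let $\eta$ be a standard cut-off for $B_\rho$, and test with $\eta^Q\min\{(u-l)_+,k-l\}$. By \eqref{flux} and \eqref{Gphase},
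\[
\int_{\{l<u<k\}}\eta^Qe\,dx\le\frac12\int_{B_\rho}\eta^Qe\,dx+cT^Q\lambda_\rho|B_\rho| .
\]
The integral of $e$ over $B_\rho\setminus\{l<u<k\}$ is at most $2\lambda_\rho|B_\rho|$, and \eqref{goal} follows.

\step{Case (III).} Now $u$ is continuous, and we may assume that $u(0)=0$. Take an integer $J\ge2+E/R^n$, and put $\rho_j:=2^{-j}R$ and $r_*:=\rho_J$. By \eqref{scales} and (III), the numbers $W_j:=\rho_j^n\lambda_{\rho_j}/h_{\rho_j}$ satisfy
\begin{equation}\label{W}
1\le2^{m+1-n-m/p_-}\le W_{j+1}/W_j\le2 .
\end{equation}

\smallskip\noindent\emph{Step 1: A test function for all scales.} For $t>0$ and $|z|\le T$ define
\[
g(t,z):=\frac{G(t)}{G((1+|z|)t)},\qquad I(t):=\int_0^Tg(t,y)\,dy,\qquad\phi(t,z):=\frac1{I(t)}\int_0^zg(t,y)\,dy .
\]
Since $(1+|z|)^{-Q}\le g\le(1+|z|)^{-p_-}$, we have $1/c\le I\le c$. Moreover, $|t\partial_tg|\le Qg$ and $1-|\phi|=I^{-1}\int_{|z|}^Tg\,dy$. It follows that
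\[
|t\partial_t\phi|\le2Q(1-|\phi|)\le c(1+|z|)g .
\]
From now on $\lambda,t,h$ denote the functions of $x$ obtained by evaluating $\lambda_\rho,t_\rho,h_\rho$ at $\rho=\max\{|x|,r_*\}$. Then $|Dh|\le ct$ and $h|Dt|\le ct^2$. Put
\[
z:=\max\{-T,\min\{u/h,T\}\},\qquad S:=B_R\cap\{|u|<Th\},\qquad\varphi:=\phi(t,z).
\]
We have $|\varphi|\le1$. Outside $S$, $|\varphi|=1$ and so $D\varphi=0$ a.e. On $S$,
\[
D\varphi=\frac{g(t,z)}{I(t)h}\,(Du+\xi)\qquad\text{with}\quad|\xi|\le c(1+|z|)t .
\]
By \eqref{flux} and \eqref{Gphase}, $\langle\sigma,Du+\xi\rangle\ge e/c-cf-cG((1+|z|)t)$. We test with $\eta\varphi$, where $\eta$ is a standard cut-off for $B_R$, and obtain
\[
\int_{S\cap B_{R/2}}\frac\lambda h\,\frac e{G((1+|z|)t)}\,dx\le c\int_{B_R}\frac{f+\lambda}h\,dx+\frac c{h_R}\int_{B_R}|\sigma|t_R\,dx .
\]
By \eqref{scales}, the first term on the right is at most $c\sum_{j=0}^JW_j$. By \eqref{flux} and \eqref{Gphase}, the second is at most $cW_0(1+E/R^n)\le c(J-1)W_0$. Using \eqref{W}, we arrive at
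\[
\sum_{j=1}^{J-1}W_j\fint_{A_{\rho_j}}\frac{\chi_S\,e}{G((1+|z|)t)}\,dx\le c\sum_{j=1}^{J-1}W_j .
\]
Thus one of these averages is at most $c$. Let $\rho=\rho_j\ge2r_*$ be the corresponding radius.

\smallskip\noindent\emph{Step 2: A bound for $u$ on $A_\rho$.} By \eqref{ratio}, on $A_\rho$ we have
\[
\big(\rho|D\log(1+|z|)|\big)^{p_-}\le c+\frac{c\,\chi_S\,e}{G((1+|z|)t)} .
\]
Since $p_->n$, Morrey's inequality on the connected annulus gives $\operatorname{osc}_{A_\rho}\log(1+|z|)\le c_1$, where $c_1=c_1(\data,K)$. We fix $T:=2\exp(c_1)$ and claim that $|u|\le Th$ on $A_\rho$.

If not, then $|z|=T$ somewhere on $A_\rho$, and so $|z|\ge1$ throughout $A_\rho$. Replacing $(u,\sigma)$ by $(-u,-\sigma)$ if necessary, we have $u\ge k:=h_\rho/c$ on $A_\rho$. Then $w:=(k-u)_+\chi_{B_\rho}$ is an admissible test function, and \eqref{flux} gives $\int_{B_\rho}G(Dw)\,dx\le c\int_{B_\rho}f\,dx$. We have $w(0)=k$ and $w=0$ on $A_\rho$. By Morrey's inequality and \eqref{ratio} with $t_1=\tau t_\rho$,
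\[
1\le c\fint_{B_\rho}\Big(\frac{|Dw|}{t_\rho}\Big)^{p_-}dx\le c\tau+c\tau^{-Q}\fint_{B_\rho}\frac{G(Dw)}{\lambda_\rho}\,dx\le c\tau+c\tau^{-Q}\frac\omega\delta
\]
for all $\tau\in(0,1)$. This is impossible if $\omega/\delta$ is small, which proves the claim.

Finally, \eqref{cacc} with $w=u$, together with \eqref{Gphase}, gives \eqref{goal}.
\end{proof}

The comparison estimate carries this smallness to all finer scales. With $N$ from Theorem~\ref{thm:comp}, put $\vartheta_0:=\min\{1/4,(2N)^{-1/m}\}$.

\begin{theorem}\label{thm:mor}
Let $0<\ve\le\vartheta_0^n$, and let $\delta_0=\delta(\data,\ve)$ be given by Theorem~\ref{thm:comp}. Assume \eqref{bmo} and \eqref{morF}, and let $\Omega_0\Subset\Omega_1\Subset\Omega$. There is $r_*\le\min\{\delta_0,R_0\}$, with the dependence stated in Theorem~\ref{thm:main} and with $\ve$ in place of $s(\Theta)$, such that for all $x_0\in\Omega_0$ and $r\le r_*$
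\[
r^\beta\le\delta_0b(x_0)\qquad\text{or}\qquad r^m\fint_{B_r(x_0)}\Big(e+\frac f{\delta_0}\Big)dx\le20^{-n}\delta_0 .
\]
\end{theorem}

\begin{proof}
Let $K:=1/\delta_0$ and $\delta_1:=\frac12(\vartheta_0/20)^n\delta_0$, and take $\omega$ from Lemma~\ref{lem:start}. Choose $R\le\min\{\delta_0,R_0,\frac12\dist(\Omega_0,\partial\Omega_1)\}$ with
\[
\omega_F(R)+R^m\le\min\{\omega,\delta_0\delta_1\},
\]
and let $r_*$ be given by the same lemma. Suppose that the first alternative fails for some $x_0$ and $r\le r_*$. Then $b(x_0)\le Kr_*^\beta$, so there is $\rho\in[r_*,R]$ with
\begin{equation}\label{small}
\rho^m\fint_{B_\rho(x_0)}e\,dx\le\delta_1 .
\end{equation}
Whenever \eqref{small} holds for a radius $\rho\le R$, Theorem~\ref{thm:comp} applies on $B_\rho(x_0)$ with $\lambda=\delta_1\rho^{-m}$. It gives
\[
\fint_{B_{\vartheta_0\rho}(x_0)}e\,dx\le N\lambda+\ve\vartheta_0^{-n}\lambda\le2N\lambda\le\delta_1(\vartheta_0\rho)^{-m}.
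\]
By induction, \eqref{small} holds at all the radii $\vartheta_0^j\rho$. Hence $r^m\fint_{B_r(x_0)}e\,dx\le\vartheta_0^{-n}\delta_1$. Since also $r^m\fint_{B_r(x_0)}f\,dx\le\delta_0\delta_1$, the second alternative holds.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: exit times and level sets}\label{sec:proof}
\noindent We use the exit time method of Acerbi and Mingione \cite{AM}, as in \cite{CM16,OP}.

\step{Step 1: Choice of the constants.} Put
\[
\ve:=\min\big\{\vartheta_0^n,\ \tfrac14\,20^{-n}(4N)^{-s(\Theta)}\big\},
\]
and take $\delta_0$ and $r_*$ from Theorem~\ref{thm:mor}. From now on $c$ may depend on $s(\Theta)$. Let $\tilde f:=f/\delta_0$ and $g:=e+\tilde f$. Fix $B_R\subset\Omega_0$ with $R\le r_*$. We may assume that $\Theta(f)\in L^1(B_R)$. For $R/2\le r_1<r_2\le R$ set
\[
\lambda_0:=\Big(\frac{20R}{r_2-r_1}\Big)^n\fint_{B_R}g\,dx .
\]

\step{Step 2: Exit times and covering.} Let $\lambda>\lambda_0$. If $y\in B_{r_1}$ and $(r_2-r_1)/20\le\rho\le r_2-r_1$, then $(g)_{B_\rho(y)}\le\lambda_0$. Hence for a.e.\ $y\in B_{r_1}\cap\{e>\lambda\}$ there is a largest $\rho_y<(r_2-r_1)/20$ with $(g)_{B_{\rho_y}(y)}=\lambda$. Vitali's lemma selects disjoint balls $B_i$ of this kind, with radii $\rho_i$, such that the balls $5B_i$ cover $B_{r_1}\cap\{e>\lambda\}$ up to a null set. We have $20B_i\subset B_{r_2}$ and
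\[
20^{-n}\lambda\le\fint_{20B_i}g\,dx\le\lambda .
\]

\step{Step 3: Level set estimate.} We apply Theorem~\ref{thm:mor} to $20B_i$. In its second alternative, the lower bound above gives $(20\rho_i)^m\lambda\le\delta_0$. So \eqref{phase} holds in either case, and Theorem~\ref{thm:comp} yields
\[
\int_{5B_i\cap\{e>N\lambda\}}e\,dx\le20^n\ve\lambda|B_i| .
\]
From $(g)_{B_i}=\lambda$ we get
\[
\lambda|B_i|\le2\int_{B_i\cap\{e>\lambda/4\}}e\,dx+2\int_{B_i\cap\{\tilde f>\lambda/4\}}\tilde f\,dx .
\]
Summing over $i$ and writing $t=N\lambda$, we find that for all $t>N\lambda_0$
\begin{equation}\label{level}
\int_{B_{r_1}\cap\{e>t\}}e\,dx\le2\cdot20^n\ve\Big(\int_{B_{r_2}\cap\{4Ne>t\}}e\,dx+\int_{B_R\cap\{4N\tilde f>t\}}\tilde f\,dx\Big).
\end{equation}

\step{Step 4: Conclusion.} For $k>0$ define the finite quantity
\[
X(\rho):=\int_{B_\rho}e\,\Theta'(\min\{e,k\})\,dx=\int_0^k\Theta''(t)\int_{B_\rho\cap\{e>t\}}e\,dx\,dt .
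\]
We use \eqref{level} for $t>N\lambda_0$, together with $\Theta'(4Nt)\le(4N)^{s(\Theta)}\Theta'(t)$ and $t\Theta'(t)\le c\Theta(t)$. By the choice of $\ve$,
\begin{align*}
X(r_1)&\le\tfrac12X(r_2)+\Theta'(N\lambda_0)\int_{B_R}e\,dx+c\int_{B_R}\Theta(f)\,dx\\
&\le\tfrac12X(r_2)+c\Big(\frac R{r_2-r_1}\Big)^{n(s(\Theta)+1)}|B_R|\,\Theta\big((g)_{B_R}\big)+c\int_{B_R}\Theta(f)\,dx .
\end{align*}
We apply Lemma~\ref{lem:iter} and let $k\to\infty$. With Jensen's inequality, this gives
\[
\fint_{B_{R/2}}\Theta(e)\,dx\le c\,\Theta\Big(\fint_{B_R}e\,dx\Big)+c\fint_{B_R}\Theta(f)\,dx .
\]
In view of \eqref{equiv}, this is \eqref{est}. The implication \eqref{CZ} follows by a covering argument. \qed

\section{Proof of Theorem \ref{thm:sharp}: the exact range}\label{sec:sharp}
\step{Step 1: Sufficiency.} Assume \eqref{sharp}. Take $p_\pm=p$ and $m:=\min\{n,\beta p/(q-p)\}$, so that \eqref{gap} holds. The first bound in \eqref{sharp} gives $s\ge n/m$. Hence $\Psi(x,F)\in L^s_{\loc}$ implies \eqref{morF}, by Remark~\ref{rem:F}. If $m=n$, we are in case (I). If $m<n$, the second bound says that $m\ge p$ or $m\ge(n-1)p/(p-1)$, and the third says that $\frac qp(n-1-p)\le n-1+\beta$. So (II) or (III) holds, and part (1) follows from Theorem~\ref{thm:main}.

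\medskip
In the remaining steps $\Omega=(-1,1)^n$, $a\equiv1$ and $\A(x,z)=\B(x,z)=|z|^{p-2}z+b(x)|z|^{q-2}z$.

\step{Step 2: Failure for $q-p>\beta ps/n$.} We first build a highly conducting ring with a thin gap. Write $x=(\varrho\cos\theta,\varrho\sin\theta,x'')$, and let $\mathbf e_\theta$ be the angular unit vector. Fix a smooth function $\zeta=\zeta(\varrho,x'')\ge0$, not identically zero, with compact support in $B_1\cap\{\varrho>1/4\}$. For small $\ve>0$, let $g_\ve$ be the $2\pi$-periodic function that rises linearly from $0$ to $1$ on $[0,\ve]$ and returns linearly to $0$ on $[\ve,2\pi]$. Put
\[
u:=\zeta g_\ve(\theta),\qquad\sigma:=\Big(\frac\zeta{\ve\varrho}\Big)^{p-1}\mathbf e_\theta .
\]
Then $\dv\sigma=0$, because the coefficient of $\mathbf e_\theta$ does not depend on $\theta$. Choose a Lipschitz function $b$, compactly supported in $B_1$, with $0\le b\le\ve^{1-p}$ and such that on $\supp\zeta$
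\[
b=0\ \text{ for }\theta\in[0,\ve],\qquad b=\ve^{1-p}\ \text{ for }\theta\in[\ve+\ve^2,2\pi-\ve^2].
\]
Define $F$ by $\A(x,F)=\A(x,Du)-\sigma$. Then \eqref{model} holds, and $F=0$ outside $\supp\zeta$.

In the gap $0<\theta<\ve$ we have $\ve Du=(\zeta/\varrho)\mathbf e_\theta+O(\ve)$. Hence $\int\Psi(x,Du)^s\,dx\ge\ve^{1-ps}/C$. Moreover $|\A(x,F)|=o(\ve^{1-p})$ uniformly in the gap, so $\Psi(x,F)=o(\ve^{-p})$ there. Outside the gap, $|Du|\le C$ and $|\A(x,F)|\le C\ve^{1-p}$. This gives $|F|\le C/\ve$ in the two layers of width $\ve^2$, and $|F|\le C$ where $b=\ve^{1-p}$. Since $\Psi(x,F)\le|\A(x,F)||F|$ and $s>1$,
\[
\int\Psi(x,F)^s\,dx\le o(\ve^{1-ps})+C\ve^{2-ps}+C\ve^{s-ps}=o(\ve^{1-ps}).
\]
Thus for each $j\ge1$ there is a block $(u,b,F)$ with $\int\Psi(x,F)^s\,dx\le2^{-j}\int\Psi(x,Du)^s\,dx$.

Choose disjoint balls in $B_{1/2}$ with centers $x_j$. With $y=(x-x_j)/r$, replace the $j$-th block by
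\[
u_j(x):=rt\,u(y),\qquad b_j(x):=t^{p-q}b(y),\qquad F_j(x):=tF(y).
\]
This preserves the equation and multiplies both energy densities by $t^p$. We choose $t=C_jr^{-n/(ps)}$ so that $\int\Psi(x,Du_j)^s\,dx=1$. Then
\[
[b_j]_{0,\beta}=C_j'\,r^{\frac{n(q-p)}{ps}-\beta},\qquad\int\Psi(x,Du_j)\,dx\le|B_r|^{1-1/s},
\]
and both quantities tend to zero with $r$. Take $r$ so small that they are at most $2^{-j}$ and that the block lies in the $j$-th ball. The sums $u=\sum u_j$, $b=\sum b_j$ and $F=\sum F_j$ give a finite energy solution with $b\in C^{0,\beta}$. It satisfies $\int_\Omega\Psi(x,F)^s\,dx\le1$ and $\int_{B_{1/2}}\Psi(x,Du)^s\,dx=\infty$.

\step{Step 3: Failure for $q-p>\beta\max\{1,\frac{p-1}{n-1}\}$.} By Step 2 we may assume that $q-p\le\beta ps/n$, and then $ps>n$. We use the construction of Balci, Diening and Surnachev \cite[Section 3 and Theorem 34]{BDS}. In the present range it provides $0\le b\in C^{0,\beta}(\overline\Omega)$, a bounded and compactly supported $w\in W^{1,1}(\Omega)$ with $Dw\in L^\Psi(\Omega)$, and a divergence free field $\xi$ in the dual space $L^{\Psi^*}(\Omega)$, such that $\int_\Omega\langle\xi,Dw\rangle\,dx\ne0$. In particular, $w$ does not belong to the closure $X$ of $C_0^\infty(\Omega)$ in the norm $\|D\cdot\|_{L^\Psi}$. The space $X$ is reflexive and contains all compactly supported Lipschitz functions.

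Let $u=w+\varphi$ minimize $\int_\Omega\Psi(x,Du)\,dx$ over $w+X$. It is a finite energy solution with $F=0$. Suppose that $\Psi(x,Du)\in L^s_{\loc}$. Then $u\in W^{1,ps}_{\loc}$, so $u$ and $\varphi$ are locally bounded. Take $\eta\in C_0^\infty(\Omega)$ with $\eta=1$ on $\supp w$.

The mollifications $\psi_\ve$ of $\eta u$ satisfy $|D\psi_\ve|^p\le C\ve^{-n/s}$. This is \eqref{moll} with $m=\beta p/(q-p)\ge n/s$. The passage from \eqref{moll} to \eqref{modconv} did not use \eqref{cases}, and therefore $\eta u\in X$.

Next, let $\varphi_k\in C_0^\infty(\Omega)$ converge to $\varphi$ in $X$, and let $\Lambda\ge\sup_{\supp\eta}|\varphi|$. The functions $\eta\max\{-\Lambda,\min\{\varphi_k,\Lambda\}\}$ are bounded in $X$ and converge to $\eta\varphi$ in $L^1$. So $\eta\varphi\in X$. Hence $w=\eta u-\eta\varphi\in X$, a contradiction.

\step{Step 4: Failure for $p<n-1$ and $q-p>\frac{p(p+\beta)}{n-1-p}$.} With $d:=n-1$, the assumption reads
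\begin{equation}\label{tube}
q(d-p)>p(d+\beta).
\end{equation}
As in the examples of Giaquinta \cite{Gq} and Marcellini \cite{Ma}, the singularity will lie on a line. We produce it by thin conducting tubes that carry large boundary values into the interior.

Write $x=(y,x_n)$, and denote balls in $\R^d$ by $B'$. For $j\ge5$ let $r_j:=2^{-j}$, $y_j:=(10r_j,0,\dots,0)$ and $M_j:=j^{-2/p}r_j^{1-d/p}$. The balls $B'_{3r_j}(y_j)$ are disjoint and lie in $B'_{1/2}$. Put
\[
b:=\sum_j(2r_j-|y-y_j|)_+^\beta,\qquad w_j:=M_j\min\Big\{1,\Big(3-\frac{|y-y_j|}{r_j}\Big)_+\Big\},\qquad w:=\sum_jw_j .
\]
Then $[b]_{0,\beta}\le1$, and $b=0$ wherever $Dw\ne0$. Thus $\int_\Omega\Psi(x,Dw_j)\,dx\le CM_j^pr_j^{d-p}=Cj^{-2}$, and $w$ has finite energy. Let $u$ minimize the energy over $w+W^{1,p}_0(\Omega)$. It is a finite energy solution with $F=0$.

Since $0\le(w_j-u)_+\le(w-u)_+$, we have $(w_j-u)_+\in W^{1,p}_0(\Omega)$. Comparing $u$ with $\max\{u,w_j\}$ gives
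\[
\int_{\{u<w_j\}}\Psi(x,Du)\,dx\le\int_\Omega\Psi(x,Dw_j)\,dx\le C .
\]
On the tube $T_j:=B'_{r_j}(y_j)\times(-1,1)$ we have $b\ge r_j^\beta$ and $w_j=M_j$. By the Poincar\'e inequality in the variable $x_n$ and by \eqref{tube},
\[
\fint_{T_j}\Big(1-\frac u{M_j}\Big)_+^q\,dx\le CM_j^{-q}r_j^{-d-\beta}=Cj^{2q/p}\,r_j^{\frac{q(d-p)}p-d-\beta}\longrightarrow0 .
\]
Consequently, for large $j$,
\[
\int_{-1/2}^{1/2}\fint_{B'_{r_j}(y_j)}|u|\,dy\,dx_n\ge\frac{M_j}2 .
\]
If $u\in W^{1,\tilde p}_{\loc}(\Omega)$ for some $\tilde p\in(p,d)$, the Sobolev inequality on the slices $B'_{1/2}\times\{x_n\}$ bounds the left-hand side by $Cr_j^{1-d/\tilde p}=o(M_j)$. This is impossible. So $\Psi(x,Du)\notin L^s_{\loc}(\Omega)$ for any $s>1$, and the proof is complete. \qed

\end{document}
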